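\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\be}{\bar\eta}
\newcommand{\bp}{\bar p}

\begin{document}
\title[Drying in finite time for the SGN equations]{On the Cauchy problem for the Serre--Green--Naghdi equations: drying in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Serre--Green--Naghdi equations over a flat bottom are locally well-posed for positive depth $h$ and $(h-1,u)\in H^s\times H^{s+1}$, $s>1/2$. We show that these local solutions need not be global. It is first proved, for every $s>1/2$, that a solution can break down only by drying, and a lower bound for the lifespan is given. For every $s<7/8$ we then construct solutions of arbitrarily small energy whose depth is initially positive and vanishes in finite time. The rate of drying and the final shape of the surface are determined. The data are smooth except at one point, where $h_0$ and $\partial_xu_0$ are H\"older continuous. Whether data that are smooth everywhere can dry is left open.
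\end{abstract}
\maketitle

\noindent{\small 2020 \emph{Mathematics Subject Classification.} 35B44, 35Q35, 76B15.}

\section{Introduction}

The subject of this paper is the Cauchy problem for the Serre--Green--Naghdi (SGN) equations
\begin{equation}\label{sgn}
\left\{\begin{aligned}
&h_t+(hu)_x=0,\\
&u_t+uu_x+2h_x=\frac1h\Big(h^3(u_{xt}+uu_{xx}-u_x^2)\Big)_x,\qquad t>0,\quad x\in\R,\\
&h(0,x)=h_0(x),\quad u(0,x)=u_0(x).
\end{aligned}\right.
\end{equation}
Here $h>0$ is the depth of a layer of water, which tends to $1$ at infinity, and $u$ is its mean horizontal velocity. The dimensional system has $gh_x$ in place of $2h_x$ and $1/(3h)$ in place of $1/h$. It reduces to \eqref{sgn} when $h_\infty$, $h_\infty/\sqrt3$ and $\sqrt{2h_\infty/(3g)}$ are taken as units of depth, horizontal length and time. The system was derived by Serre \cite{Se}, Su and Gardner \cite{SG}, and Green and Naghdi \cite{GN}. It is the standard model for long water waves of large amplitude, and it approximates the water-wave problem in the shallow regime \cite{Li,La}. With $D=\partial_t+u\partial_x$, the second equation reads
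\begin{equation}\label{mom}
hDu+P_x=0,\qquad P=h^2(1+D^2h),
\end{equation}
where $P$ is the pressure integrated over the depth. Solutions conserve the energy
\begin{equation}\label{energy}
E=\int_\R\Big(\frac12hu^2+\frac12h^3u_x^2+(h-1)^2\Big)dx .
\end{equation}

Local well-posedness of \eqref{sgn} for $(h_0-1,u_0)\in H^s\times H^{s+1}$ and $\inf h_0>0$ was proved by Li \cite{Li} and Israwi \cite{Is} for $s>3/2$, and by Inci \cite{In} for $s>1/2$. Since $E$ does not keep $h$ away from zero, it is natural to ask:
\begin{center}
\emph{Are these solutions global, or can they become singular in finite time?}
\end{center}
For the unidirectional reductions of \eqref{sgn} derived in \cite{CL}, the Camassa--Holm and Degasperis--Procesi equations, the corresponding question has a complete answer: waves break, and the data that break are known \cite{CE,Mc,LYY}. For \eqref{sgn} itself it has remained open. The closest results known to us are of two kinds. Bae and Granero-Belinch\'on \cite{BG} proved that certain solutions are not global when the surface already touches the bottom at the initial time; see also \cite{CFOPT}. Such data lie outside the well-posedness class above. Liu, Pego and Pu \cite{LPP} and Guelmame \cite{Gu} proved gradient blow-up for modified systems, whose energy contains an additional term in $h_x^2$. To our knowledge, no singularity has been obtained for \eqref{sgn} from data with positive depth, at any regularity.

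The goal of this paper is to produce such singularities, and to show that they are always of one type.

Our starting point for the blow-up scenario is the argument of Gui, Liu, Olver and Qu \cite{GLOQ} and of Fu, Gui, Liu and Qu \cite{FGLQ} for the modified Camassa--Holm equation. There a density $m$ satisfies $m(t,q)q_x=m_0$ along the flow $q$. Two differentiations along a characteristic remove the quadratic slope term. The remaining nonlocal terms have a sign or are bounded by conserved quantities, so that $1/m$ can be compared with a parabola in time.

The depth in \eqref{sgn} obeys the same transport law, and $D^2h=Ph^{-2}-1$, where the nonlocal term $P$ is positive. Thus $h$ lies above a parabola on each characteristic, and $E$ bounds $P$ as long as $h$ stays away from zero. It follows that, for every $s>1/2$, the lifespan is finite only if $\inf h\to0$ (see Theorem \ref{t-scenario}). In particular there is no wave breaking at positive depth. The same parabola gives an explicit lower bound for the lifespan (see Theorem \ref{t-life}).

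The positivity of $P$ works against drying, so no inequality on a single characteristic is available to force it. We consider instead the reciprocal $1/h$, integrated over a thin bundle of characteristics. This integral is the width of the bundle. Near a sharp cusp of the surface, the width follows a parabola in time whose coefficient is set by the surrounding fluid, and this determines the pressure at the tip. In this way we prove the main result (see Theorem \ref{t-main} and Corollary \ref{c-main}):
\begin{quote}
\emph{For every $s\in(\frac12,\frac78)$ there are data in $H^s\times H^{s+1}$, with positive depth and arbitrarily small energy, for which the solution of \eqref{sgn} reaches the bottom at a finite time $T$.}
\end{quote}
More precisely, $h(t,0)\sim A(T-t)^a$, and the surface ends in a prescribed cusp of the form $|x|^{a/2}$, where $a\in(\frac65,2)$ is arbitrary. The solution is built backwards from the singular time, a strategy familiar from dispersive equations \cite{Me}.

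The data have $h_0\in C^\kappa$ and $u_0\in C^{1,\kappa}$, where $\kappa<3/8$ can be as close to $3/8$ as we wish, and they are smooth for $x\ne0$. The result is in this respect an analogue of Elgindi's theorem on $C^{1,\alpha}$ solutions of the Euler equations \cite{El}. It answers the question above for $s<7/8$. We do not answer it for $s\ge7/8$, and in particular not for smooth data.

Section 2 collects some tools and rewrites \eqref{sgn} along characteristics. Section 3 contains a short proof of local well-posedness. The blow-up scenario and the lower bound for the lifespan are obtained in Section 4. The drying solutions are constructed in Section 5.

\smallskip
\noindent\emph{Notation.} Function spaces are taken over $\R$ unless another domain is indicated, and $\|\cdot\|_r$ is the $L^r$ norm. We write $f\asymp g$ if $C^{-1}g\le f\le Cg$. For $s>1/2$ we set
\[
X^s=\{(h,u):\ h-1\in H^s,\ u\in H^{s+1},\ \inf h>0\}.
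\]

\section{Preliminaries}

We begin with standard facts about Sobolev spaces.

\begin{lem}[\cite{BCD}]\label{l-moser}
Let $s>1/2$ and $0\le r\le s$. Then
\[
\|fg\|_{H^r}\le C\|f\|_{H^s}\|g\|_{H^r},\qquad
\|fg\|_{H^s}\le C\big(\|f\|_\infty\|g\|_{H^s}+\|g\|_\infty\|f\|_{H^s}\big).
\]
If $F$ is smooth and $F(0)=0$, then $f\mapsto F(f)$ is Lipschitz on bounded subsets of $H^s$, and $\|F(f)\|_{H^s}\le C(\|f\|_\infty)\|f\|_{H^s}$.
\end{lem}

\begin{lem}\label{l-comp}
Let $s>1/2$. Consider the maps $\varphi:\R\to\R$ with $\varphi'-1\in H^s$ and $\inf\varphi'>0$, with the topology of $(\varphi(0),\varphi'-1)\in\R\times H^s$. For $0\le r\le s+1$, the functions $f\circ\varphi$ and $f\circ\varphi^{-1}$ belong to $H^r$ and depend continuously on $f\in H^r$ and $\varphi$.
\end{lem}

\begin{proof}
Composition with a bi-Lipschitz map is bounded on $L^2$ and $H^1$, hence on $H^r$ for $0\le r\le1$. Continuity is clear for $f\in C_c^\infty$ and follows in general by density. For $r>1$ use induction, Lemma \ref{l-moser}, and the formulas $(f\circ\varphi)'=(f'\circ\varphi)\varphi'$ and $(f\circ\varphi^{-1})'=(f'/\varphi')\circ\varphi^{-1}$.
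\end{proof}

\begin{lem}\label{l-ell}
Let $V$ be bounded and measurable, with $V\ge V_0>0$.

(i) For $F\in L^\infty$, the equation $-w''+Vw=F$ has a unique bounded solution on $\R$. It satisfies $\|w\|_\infty\le\|F\|_\infty/V_0$, and $w\ge0$ if $F\ge0$. The same holds on $(0,\infty)$ with $w'(0)=0$.

(ii) Let $F\in L^1(0,\infty)$ and $f\ge0$. The bounded solution of $-w''+Vw=F$ on $(0,\infty)$ with $w'(0)=-f$ satisfies
\begin{equation}\label{ell1}
\|Vw\|_1\le f+\|F\|_1,\qquad \|w'\|_\infty\le\|w''\|_1\le f+2\|F\|_1,
\end{equation}
\begin{equation}\label{ell2}
w(0)\int_0^\infty V\phi\,dy=f+\int_0^\infty F\phi\,dy .
\end{equation}
Here $\phi$ is the decaying solution of $\phi''=V\phi$ with $\phi(0)=1$, and
\begin{equation}\label{ell3}
0<\phi(y)\le e^{-\sqrt{V_0}\,y},\qquad 1-\phi(y)\le y\int_0^\infty V\phi .
\end{equation}
\end{lem}

\begin{proof}
Part (i) and the first bound in \eqref{ell3} follow from the maximum principle. The second holds because $\phi$ is convex and $-\phi'(0)=\int V\phi$. The Neumann Green function $G$ is positive and satisfies $\int_0^\infty V(y)G(y,y')\,dy=1$. Since $w=fG(\cdot,0)+\int G(\cdot,y')F(y')\,dy'$, we get \eqref{ell1}. Multiplying the equation by $\phi$ and integrating by parts gives \eqref{ell2}.
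\end{proof}

We shall also use two classical theorems.

\begin{lem}[Wiener, see {\cite[Chapter 2]{GLS}}]\label{l-wiener}
If $k\in L^1$ is real and its Fourier transform never equals $1$, then there is a real $j\in L^1$ with $j=k+k*j$.
\end{lem}

\begin{lem}[Schauder--Tychonoff, see {\cite[Chapter V]{DS}}]\label{l-schauder}
A continuous map of a nonempty closed convex subset of a Fr\'echet space into a compact subset of that set has a fixed point.
\end{lem}

We now put \eqref{sgn} in a nonlocal form. The first equation gives $D^2h=-h(Du_x-u_x^2)$. Divide the first equation in \eqref{mom} by $h$, differentiate it in $x$, and eliminate $Du_x$. This shows that \eqref{sgn} is equivalent to
\begin{equation}\label{nonlocal}
h_t+(hu)_x=0,\qquad u_t+uu_x+\frac{P_x}h=0,\qquad
-\Big(\frac{P_x}h\Big)_x+\frac P{h^3}=\frac1h+2u_x^2,
\end{equation}
with $P$ bounded. The use of an elliptic equation for the pressure is known from numerical work, see \cite{GNST}. By a \emph{solution} of \eqref{sgn} we mean a pair $(h,u)\in C([0,T);X^s)$ that satisfies \eqref{nonlocal} in the sense of distributions. Such a velocity is $C^1$ with bounded derivative in $x$.

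We label the characteristics by mass:
\[
q_t(t,y)=u(t,q(t,y)),\qquad \int_0^{q(0,y)}h_0\,dx=y .
\]
Let $\eta$, $v$ and $p$ denote $h$, $u$ and $P$ evaluated at $(t,q(t,y))$. The first two equations in \eqref{nonlocal} become
\begin{equation}\label{lag}
\eta\,q_y=1,\qquad (1/\eta)_t=v_y,\qquad v_t=-p_y ,
\end{equation}
so that $(1/\eta)_{tt}=-p_{yy}$. Combining this with the third equation, we obtain
\begin{align}
\eta_{tt}&=p\,\eta^{-2}-1,\label{ode}\\
-p_{yy}+\eta^{-4}p&=\eta^{-2}+2\eta_t^2\eta^{-3}.\label{ell}
\end{align}
Conversely, let $(\eta-1,\eta_t)\in C^1([0,T);H^s\times H^s)$ solve \eqref{ode}--\eqref{ell} with $\inf_y\eta>0$, and let $v$ and $q$ satisfy the first two relations in \eqref{lag} at one time, with $v\in L^2$. Define $v$ and $q$ at all times by $v_t=-p_y$ and $q_t=v$. Since \eqref{ode}--\eqref{ell} imply $(1/\eta)_{tt}=-p_{yy}$, the relations \eqref{lag} persist. Then $(h,u)=(\eta,v)\circ q^{-1}$ is a solution of \eqref{sgn}. By Lemma \ref{l-comp}, both passages preserve the Sobolev regularity and are continuous. The system is invariant under $(t,v)\mapsto(-t,-v)$.

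\section{Local well-posedness}

The following result is due to Inci \cite{In}, whose proof is also Lagrangian. We include a proof because the estimate \eqref{tame} is needed in Section 4.

\begin{thm}\label{t-lwp}
Let $s>1/2$ and $(h_0,u_0)\in X^s$. Then \eqref{sgn} has a unique maximal solution $(h,u)\in C([0,T^*);X^s)$. On compact subintervals of $[0,T^*)$ it depends continuously on the data. The energy \eqref{energy} is conserved.
\end{thm}

\begin{lem}\label{l-tame}
Let $\eta-1,\zeta\in H^s$ with $\inf\eta>0$, and let $p$ solve \eqref{ell} with $\zeta$ in place of $\eta_t$. The map $(\eta,\zeta)\mapsto p-1\in H^{s+2}$ is Lipschitz on bounded sets on which $\eta$ is bounded away from zero. Moreover,
\begin{equation}\label{tame}
\|p-1\|_{H^{s+2}}\le C\big(\|\eta-1\|_{H^s}+\|\zeta\|_{H^s}\big),
\end{equation}
where $C$ depends only on $s$ and the $L^\infty$ norms of $\eta$, $1/\eta$ and $\zeta$.
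\end{lem}

\begin{proof}
The function $\pi=p-1$ satisfies
\begin{equation}\label{pi}
-\pi_{yy}+\eta^{-4}\pi=F:=\eta^{-2}-\eta^{-4}+2\zeta^2\eta^{-3}.
\end{equation}
Hence $\|\pi\|_2\le C\|F\|_2$ and $\|\pi\|_\infty\le C\|F\|_\infty$. Write $(1-\partial_y^2)\pi=F+(1-\eta^{-4})\pi$. Elliptic regularity and Lemma \ref{l-moser} give
\[
\|\pi\|_{H^{s+2}}\le C\big(\|F\|_{H^s}+\|\pi\|_\infty\|\eta-1\|_{H^s}+\|\pi\|_{H^s}\big).
\]
The last term is absorbed by interpolation between $L^2$ and $H^{s+2}$, and \eqref{tame} follows. The same argument, applied to the difference of two solutions, gives the Lipschitz bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-lwp}]
By Lemma \ref{l-tame}, \eqref{ode} is an ordinary differential equation for $(\eta-1,\eta_t)$ in an open subset of $H^s\times H^s$, with a locally Lipschitz right-hand side. Existence, uniqueness and continuous dependence follow from Picard's theorem and the correspondence in Section 2. In the variable $y$,
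\begin{equation}\label{energyL}
E=\int_\R\Big(\frac12v^2+\frac12\eta_t^2+\frac{(\eta-1)^2}{\eta}\Big)dy .
\end{equation}
By \eqref{lag} and \eqref{ode}, the time derivative of the integrand is $-((p-1)v)_y$. Thus $E$ is constant.
\end{proof}

\section{The blow-up scenario and a lower bound for the lifespan}

We now show that drying is the only way in which a solution can break down.

\begin{thm}\label{t-scenario}
Let $s>1/2$, and let $(h,u)$ be a maximal solution in $X^s$ with finite lifespan $T^*$. Then
\begin{equation}\label{dry}
\inf_{x\in\R}h(t,x)\le\big(T^*+\|h_0\partial_xu_0\|_\infty\big)(T^*-t),\qquad 0\le t<T^*.
\end{equation}
Hence the lifespan is finite if and only if $\inf_xh$ tends to zero in finite time. In particular, it does not depend on $s$.
\end{thm}

\begin{proof}
By \eqref{ell} and Lemma \ref{l-ell} (i) we have $p\ge0$. Therefore
\begin{equation}\label{convex}
\eta_{tt}\ge-1 .
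\end{equation}
Suppose that $\eta\ge d>0$ on $[0,T^*)\times\R$. We first bound $p$ from above. By \eqref{energyL}, the set $\{\eta>2\}$ has measure at most $2E$. So each interval $I$ of length $2E+1$ contains a set of measure at least $1$ on which $\eta\le2$. For $\psi\in H^1$ this gives
\[
\sup_I\psi^2\le32\int_I\eta^{-4}\psi^2\,dy+2|I|\int_I\psi_y^2\,dy .
\]
Summing over a partition of $\R$, we get $\|\psi\|_{H^1}^2\le C_E\int(\psi_y^2+\eta^{-4}\psi^2)\,dy$. Multiply \eqref{pi} by $\pi$. Since $|\eta^{-2}-\eta^{-4}|^2\le C_d(\eta-1)^2/\eta$, we find
\[
\|\pi\|_{H^1}^2\le C_{E,d}\big(\sqrt E\,\|\pi\|_2+E\|\pi\|_\infty\big).
\]
Thus $p$ is bounded on $[0,T^*)\times\R$. By \eqref{ode}, so are $\eta_{tt}$, $\eta_t$ and $\eta$. Now \eqref{tame}, Lemma \ref{l-moser} and Gronwall's inequality show that $(\eta-1,\eta_t)$ is bounded in $H^s\times H^s$. By Lemma \ref{l-tame} the solution extends beyond $T^*$, which is a contradiction.

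Consequently $\inf_y\eta(t_n)\to0$ along a sequence $t_n\to T^*$. By \eqref{convex}, $\eta_t\ge-C_0$ with $C_0=T^*+\|h_0\partial_xu_0\|_\infty$. Hence $\inf_y\eta(t)\le\inf_y\eta(t_n)+C_0(t_n-t)$ for $t<t_n$, and \eqref{dry} follows.
\end{proof}

\begin{thm}\label{t-life}
For $s>1/2$ and $(h_0,u_0)\in X^s$, the lifespan satisfies
\[
T^*\ge\inf_{x\in\R}\Big(\sqrt{(h_0\partial_xu_0)^2+2h_0}-h_0\partial_xu_0\Big).
\]
\end{thm}

\begin{proof}
Along the characteristic that starts at $x$, \eqref{convex} gives
\[
\eta\ge h_0-t\,h_0\partial_xu_0-\tfrac12t^2=\tfrac12(t_+-t)(t+2h_0/t_+),
\]
where $t_+(x)$ is the expression under the infimum. The function $t_+$ is bounded. If $T^*<\inf t_+$, then $\eta$ is bounded away from zero on $[0,T^*)$, contrary to Theorem \ref{t-scenario}.
\end{proof}

\begin{rmk}
This bound does not deteriorate when $\partial_xu_0$ is very negative. For the Camassa--Holm equation, by contrast, a steep negative slope causes rapid breaking \cite{CE}.
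\end{rmk}

\section{Blow-up data}

We now show that the scenario of Theorem \ref{t-scenario} occurs.

\begin{thm}\label{t-main}
Let $\frac65<a<2$ and $\kappa=\frac{2a-1}{2a+4}$. Let $H$ be an even function, smooth and positive on $\R\setminus\{0\}$, equal to $1$ for large $|x|$ and to a positive multiple of $|x|^{a/2}$ for small $|x|$. Then there are $T>0$, $A>0$ and a solution $(h,u)$ of \eqref{sgn}, which belongs to $C([0,T);X^s)$ for every $s\in(\frac12,\frac12+\kappa)$, with the following properties.
\begin{itemize}
\item[i)] The data satisfy $\inf h_0>0$, $h_0\in C^\kappa$ and $\partial_xu_0\in C^\kappa$. They are $C^\infty$ on $\R\setminus\{0\}$, $h_0$ is even and $u_0$ is odd.
\item[ii)] The lifespan is $T$, and
\[
\lim_{t\uparrow T}\frac{h(t,0)}{(T-t)^a}=A,\qquad \lim_{t\uparrow T}(T-t)\,u_x(t,0)=a .
\]
\item[iii)] As $t\uparrow T$, $h(t)\to H$ and $u(t)\to0$ uniformly on $\R$. The energy is $E=\int_\R(H-1)^2dx$.
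\end{itemize}
\end{thm}

Since $\kappa\to3/8$ as $a\to2$, and since $\|H-1\|_2$ can be arbitrarily small, we obtain the following consequence.

\begin{cor}\label{c-main}
For every $s\in(\frac12,\frac78)$ and $\varepsilon>0$ there is $(h_0,u_0)\in X^s$ with $E<\varepsilon$ whose solution has finite lifespan. Thus \eqref{sgn} is not globally well-posed in $X^s$, even for small energy.
\end{cor}

\begin{rmk}
In \cite{BG} the dry point is present in the data. Here it is created by the evolution, inside the class where the Cauchy problem is well-posed. Also, $u_x$ tends to $+\infty$ at the dry point, whereas in wave breaking it tends to $-\infty$.
\end{rmk}

\begin{rmk}
Let $d>0$ and $s<\frac12+\kappa$. By Theorems \ref{t-lwp} and \ref{t-scenario}, every neighborhood of $(h_0,u_0)$ in $X^s$ contains $C^\infty$ data whose solution is still smooth when its depth falls below $d$, at some time before $T$. So even for smooth solutions the depth admits no positive lower bound in terms of the time, $\inf h_0$ and the norm of the data in $H^s\times H^{s+1}$, $s<7/8$. We do not claim that $7/8$ is optimal.
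\end{rmk}

For the proof we reverse time. Until the last step, $t$ denotes the time remaining before the singularity. We look for a solution of \eqref{ode}--\eqref{ell} on $0<t\le T$, even in $y$, which starts at rest from the profile $H$ and leaves the bottom at once. By symmetry we work on $y>0$, with $p_y(t,0)=0$.

\subsection{The pressure of the cusp}

Let $\eta_0$ be the profile $H$ in the mass variable, that is, $\eta_0(y)=H(x)$ for $y=\int_0^xH$. It is smooth and positive for $y>0$ and equals $1$ for large $y$. There are $b,y_1>0$ such that
\[
\eta_0(y)=\sigma^a\quad\text{and}\quad\sigma\le1\quad\text{for }0<y\le y_1,\qquad\text{where }\ \sigma=\sigma(y):=b\,y^{1/(a+2)} .
\]
We regard $\sigma$ as defined for all $y>0$, and we put
\[
\rho=t+\sigma,\qquad \mu=t^{2a-2}\rho^{-3a}.
\]
Since $dy=C\sigma^{a+1}d\sigma$ and $a>1$, we have, for all $t>0$ and $R>0$,
\begin{equation}\label{mu}
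\int_0^\infty\mu\,dy=C,\qquad \int_{\{\sigma>Rt\}}\mu\,dy\le CR^{2-2a}.
\end{equation}

\begin{lem}\label{l-p0}
There is $p_0\in C^1([0,\infty))$, smooth for $y>0$, such that
\[
-p_0''+\eta_0^{-4}p_0=\eta_0^{-2},\qquad p_0(0)=0,\qquad f:=p_0'(0)>0,
\]
and $p_0-1$ is a multiple of $e^{-y}$ for large $y$.
\end{lem}

\begin{proof}
Because $a<2$, the functions $y\eta_0^{-4}$ and $\eta_0^{-2}$ are integrable near $0$. Hence the Volterra equations
\[
\psi_0(y)=y+\int_0^y(y-y')\eta_0^{-4}\psi_0\,dy',\qquad
\psi_1(y)=\int_0^y(y-y')\big(\eta_0^{-4}\psi_1-\eta_0^{-2}\big)dy'
\]
can be solved by iteration among functions that are $O(y)$ at $0$. The iteration gives $\psi_0\ge y$ and $\psi_1\le0$. Both functions are $C^1$ up to $0$, with $\psi_0'(0)=1$ and $\psi_1'(0)=0$. For large $y$,
\[
\psi_0=A_0e^y+A_0'e^{-y},\qquad \psi_1=1+A_1e^y+A_1'e^{-y}.
\]
The inequalities force $A_0>0>A_1$. Take $f=-A_1/A_0$ and $p_0=\psi_1+f\psi_0$.
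\end{proof}

\subsection{A self-similar model}

Near the tip we expect gravity to be negligible and the pressure to be nearly independent of $y$. We therefore consider, for $\lambda>0$ and all $y>0$, the model
\begin{equation}\label{model}
\be_{tt}=\bp\,\be^{-2},\qquad \bp(t)=\lambda t^{3a-2},\qquad \be(0,y)=\sigma^a,\quad \be_t(0,y)=0 .
\end{equation}
Its solution is $\be=\sigma^a\Phi(t/\sigma)$, where
\[
\Phi''(r)=\lambda r^{3a-2}\Phi(r)^{-2},\qquad \Phi(0)=1,\quad\Phi'(0)=0 .
\]
The function $\Phi$ is increasing and exists for all $r\ge0$.

\begin{lem}\label{l-model}
Let $A=(\lambda/(a(a-1)))^{1/3}$. There is $\nu>0$ such that, as $r\to\infty$,
\begin{equation}\label{Phi}
\Phi(r)=Ar^a(1+O(r^{-\nu})),\qquad \Phi'(r)=aAr^{a-1}(1+O(r^{-\nu})).
\end{equation}
For all $t,y>0$,
\begin{equation}\label{barb}
\be\asymp\rho^a,\qquad \bp\,\be^{-2}\le Ct^{a-2},\qquad 0\le\be_t\le Ct^{a-1}.
\end{equation}
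The integrals
\[
M=\bp\int_0^\infty\be^{-4}dy,\qquad N=2\int_0^\infty\be_t^2\be^{-3}dy
\]
are finite and independent of $t$, and $\lambda$ can be chosen so that
\begin{equation}\label{balance}
M=f+N .
\end{equation}
\end{lem}

\begin{proof}
The function $Z(z)=e^{-az}\Phi(e^z)$ satisfies
\[
Z''+(2a-1)Z'+W'(Z)=0,\qquad W(Z)=\tfrac12a(a-1)Z^2+\lambda/Z .
\]
The potential $W$ tends to infinity at $0$ and at $\infty$. Its only critical point is $A$, and $W''(A)>0$. The quantity $\frac12Z'^2+W(Z)$ decreases at the rate $(2a-1)Z'^2$, so $(Z,Z')\to(A,0)$ by the invariance principle. This equilibrium is a hyperbolic sink, hence the convergence is exponential. This proves \eqref{Phi} and the first two bounds in \eqref{barb}. The third follows by integration in $t$.

The integrands of $M$ and $N$ are $O(\mu)$, so the integrals converge by \eqref{mu}. They are independent of $t$ by scaling. Now
\[
-(1/\be)_{tt}=\bp\,\be^{-4}-2\be_t^2\be^{-3}.
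\]
Integrating twice in $t$ and once in $y$, we find that the loss of width is an exact parabola:
\[
\int_0^\infty\Big(\frac1{\sigma^a}-\frac1{\be(t,y)}\Big)dy=\frac12(M-N)\,t^2 .
\]
The left-hand side is positive. Also, $\be$ is obtained from the solution for $\lambda=1$ by replacing $t$ with $\lambda^{1/(3a)}t$. Hence $M-N$ is a positive constant times $\lambda^{2/(3a)}$, and \eqref{balance} holds for one value of $\lambda$.
\end{proof}

We fix this value of $\lambda$. The linearization of \eqref{model} has the coefficient $\bar c=2\bp\,\be^{-3}$.

\begin{lem}\label{l-lin}
Fix $y>0$ and $t_1\ge0$, and let $\delta_{tt}+(\bar c+c_1)\delta=F$ on $[t_1,t_2]$, where $\int_{t_1}^{t_2}\rho|c_1|\,dt\le C_1$. Then, for $t\in[t_1,t_2]$,
\begin{equation}\label{lin}
\frac{|\delta|+\rho|\delta_t|}{\rho^{1/2}}(t)\le C\,\frac{|\delta|+\rho|\delta_t|}{\rho^{1/2}}(t_1)+C\int_{t_1}^t\rho(t')^{1/2}|F(t')|\,dt',
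\end{equation}
where $C$ depends only on $a$, $\lambda$ and $C_1$.
\end{lem}

\begin{proof}
In the variable $z=\log\rho$ the equation is
\[
\delta_{zz}-\delta_z+2a(a-1)\delta=\rho^2F-\theta\delta,\qquad \theta=\rho^2(\bar c+c_1)-2a(a-1).
\]
By \eqref{Phi}, $\rho^2\bar c-2a(a-1)=O((\sigma/\rho)^{\min(\nu,1)})$. Hence $\int|\theta|\,dz\le C+C_1$. Since $8a(a-1)>1$, the characteristic roots of the left-hand side are distinct and have real part $\frac12$. Now apply Duhamel's formula and Gronwall's inequality to $e^{-z/2}(|\delta|+|\delta_z|)$.
\end{proof}

Let $\Gamma(t,t')$ be the solution of $\Gamma_{tt}+\bar c\,\Gamma=0$ with $\Gamma=0$ and $\Gamma_t=1$ at $t=t'$. By \eqref{lin}, uniformly in $y$,
\begin{equation}\label{Gamma}
|\Gamma_t(t,t')|\le C,\qquad |\Gamma(t,t')|\le Ct,\qquad 0\le t'\le t .
\end{equation}
For a bounded function $\xi(t)$, the first-order response of \eqref{model} to replacing $\bp$ with $\bp(1+\xi)$ is
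\begin{equation}\label{delta}
\delta(t,y)=\int_0^t\Gamma(t,t')\,(\bp\,\be^{-2})(t')\,\xi(t')\,dt' .
\end{equation}
We define
\begin{equation}\label{K}
K\xi(t)=\frac1M\int_0^\infty\Big(4\be_t\be^{-3}\delta_t-6\be_t^2\be^{-4}\delta+4\bp\,\be^{-5}\delta\Big)dy .
\end{equation}
We shall see that $K\xi$ is the resulting relative change of the pressure at the tip. This feedback need not be small, so we must invert $I-K$. Set
\[
\gamma_0=\tfrac12(2-a)(a-1),
\]
and note that $\gamma_0<2-a<1<3a-2$.

\begin{lem}\label{l-inv}
There is $\gamma\in(0,\gamma_0/2)$ with the following property. For each $T>0$ there is a linear operator $\mathcal S$ on the continuous functions $R$ on $(0,T]$ with $|R|=O(t^\gamma)$, such that
\begin{equation}\label{S}
(I-K)\mathcal SR=R\quad\text{on }(0,T],\qquad \sup t^{-\gamma}|\mathcal SR|\le C\sup t^{-\gamma}|R|,
\end{equation}
with $C$ independent of $T$. After conjugation by $t^\gamma$, both $K$ and $\mathcal S-I$ are convolutions in the variable $\log t$ with fixed integrable functions.
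\end{lem}

\begin{proof}
Inserting \eqref{delta} in \eqref{K}, we get $K\xi(t)=\int_0^t\mathsf k(t,t')\xi(t')\,dt'$. By \eqref{barb},
\[
\be_t\be^{-3}+t\,\be_t^2\be^{-4}+t\,\bp\,\be^{-5}\le Ct^{1-a}\mu .
\]
Together with \eqref{mu}, \eqref{barb} and \eqref{Gamma}, this gives $|\mathsf k(t,t')|\le Ct^{1-a}t'^{\,a-2}$. Under the dilation of $(t,t',\sigma)$, the quantities $\be$, $\bp$, $\Gamma$ and $dy$ are homogeneous of degrees $a$, $3a-2$, $1$ and $a+2$. Thus $\mathsf k$ is homogeneous of degree $-1$, and
\[
\mathsf k(t,t')=\frac1{t'}\,k\Big(\log\frac t{t'}\Big),\qquad |k(z)|\le Ce^{-(a-1)z}\quad\text{for }z\ge0 .
\]
Put $k=0$ for $z<0$. The Laplace transform of $k$ is holomorphic in the right half-plane and tends to $0$ at $+\infty$. So it equals $1$ at no more than countably many points. Choose $\gamma\in(0,\gamma_0/2)$ different from all their real parts. Lemma \ref{l-wiener} then applies to $k_\gamma(z)=e^{-\gamma z}k(z)$ and yields $j\in L^1$ with $j=k_\gamma+k_\gamma*j$. Extend $R$ by zero for $t>T$, and set
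\[
\mathcal SR(t)=R(t)+\int_0^T\Big(\frac t{t'}\Big)^\gamma j\Big(\log\frac t{t'}\Big)R(t')\,\frac{dt'}{t'} .
\]
Then $(I-K)\mathcal SR=R$ on $(0,\infty)$. Since $K\xi(t)$ involves only times $t'\le t$, we may restrict this identity to $(0,T]$.
\end{proof}

\subsection{The nonlinear problem}

For $B\ge1$ and $0<T\le1$, let $\mathcal W$ be the set of continuous functions $w$ on $(0,T]\times[0,\infty)$ such that, for every $t$,
\begin{equation}\label{W}
\|w(t)\|_1\le B,\qquad \|w_y(t)\|_\infty\le B,\qquad w(t,0)=\bp(t)(1+\xi(t))\quad\text{with }|\xi(t)|\le t^\gamma .
\end{equation}
These bounds imply $|w|\le2B$. The set $\mathcal W$ is convex, and it is closed for locally uniform convergence. It contains $\bp e^{-y}$ if $T$ is small.

In the next two lemmas, $C$ and all implicit constants are independent of $B$, $T$ and $w$, and ``$T$ small'' means small in terms of $B$. Given $w\in\mathcal W$, we put $p=p_0+w$ and solve, for each $y>0$,
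\begin{equation}\label{part}
\eta_{tt}=p\,\eta^{-2}-1,\qquad \eta(0,y)=\eta_0(y),\quad\eta_t(0,y)=0 .
\end{equation}

\begin{lem}\label{l-part}
If $T$ is small, then $\eta$ exists on $[0,T]$ for every $y>0$. For $y\ge y_1$ we have $\eta\asymp1$ and
\begin{equation}\label{far}
|\eta-\eta_0|+|\eta_t|\le C\int_0^t\big(e^{-y}+|w(t',y)|\big)dt' .
\end{equation}
For $0<y\le y_1$, the difference $e=\eta-\be$ and the function $\delta$ in \eqref{delta} satisfy
\begin{equation}\label{near}
|e|+t|e_t|\le Ct^{a+\gamma},\qquad |e-\delta|+t|e_t-\delta_t|\le Ct^{a+3\gamma/2}.
\end{equation}
In particular $\eta\asymp\rho^a$, $|\eta_t|\le Ct^{a-1}$ and $|\eta-\eta_0|\le Ct^a$ there.
\end{lem}

\begin{proof}
For $y\ge y_1$ we have $\eta_0\asymp1$ and $|p|\le C+2B$, so $\eta\asymp1$ if $T$ is small. Write
\[
\eta_{tt}=(p_0\eta_0^{-2}-1)+p_0(\eta^{-2}-\eta_0^{-2})+w\eta^{-2}.
\]
The first term is $O(e^{-y})$, and Gronwall's inequality gives \eqref{far}.

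For every $y>0$, \eqref{barb} and \eqref{Gamma} give
\begin{equation}\label{deltab}
|\delta|+t|\delta_t|\le Ct^{a+\gamma}.
\end{equation}
Now let $y\le y_1$. By Lemma \ref{l-p0} and \eqref{W},
\begin{equation}\label{Q}
p=\bp(1+\xi)+Q,\qquad |Q|\le CB\sigma^{a+2}.
\end{equation}
For fixed $y$ we have $e=O(t^2)$ as $t\to0$. So the inequality $|e|\le t^{a+3\gamma/4}$ holds on some initial interval. As long as it holds, $\eta\asymp\rho^a$ and $|Q\eta^{-2}-1|\le CB$. Moreover,
\[
(e-\delta)_{tt}+\bar c\,(e-\delta)=F,
\]
where
\[
F=\bp\big(\eta^{-2}-\be^{-2}+2\be^{-3}e\big)+\bp\,\xi\big(\eta^{-2}-\be^{-2}\big)+Q\eta^{-2}-1 .
\]
Since $|e|/\be\le Ct^{3\gamma/4}$ and $a-2+3\gamma/2<0$, we obtain, for $T$ small,
\[
|F|\le Ct^{a-2+3\gamma/2}+CB\le Ct^{a-2+3\gamma/2}.
\]
By \eqref{Gamma}, this gives the second bound in \eqref{near}, and \eqref{deltab} then gives the first. For $T$ small the first bound strictly improves the assumed inequality. Hence both bounds hold on $[0,T]$.
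\end{proof}

For $0<t\le T$, the functions $\eta$, $1/\eta$ and $\eta_t$ are bounded in $y$. Let $\tilde p(t,\cdot)$ be the bounded solution of
\begin{equation}\label{ptilde}
-\tilde p_{yy}+\eta^{-4}\tilde p=\eta^{-2}+2\eta_t^2\eta^{-3}\quad\text{for }y>0,\qquad \tilde p_y(t,0)=0 .
\end{equation}
Define $\tilde w=\tilde p-p_0$, and define $\tilde\xi$ by $\tilde w(t,0)=\bp(t)(1+\tilde\xi(t))$.

\begin{lem}\label{l-press}
If $T$ is small, then for $0<t\le T$,
\begin{equation}\label{wb}
\|\tilde w(t)\|_1+\|\tilde w_y(t)\|_\infty+\|\tilde w_{yy}(t)\|_1\le C,
\end{equation}
\begin{equation}\label{xib}
\tilde\xi=K\xi+R,\qquad |R(t)|\le Ct^{3\gamma/2}.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{l-p0},
\[
-\tilde w_{yy}+\eta^{-4}\tilde w=2\eta_t^2\eta^{-3}+S,\qquad \tilde w_y(t,0)=-f,
\]
where $S=(\eta^{-2}-\eta_0^{-2})-p_0(\eta^{-4}-\eta_0^{-4})$. For $y\le y_1$ we have $|p_0|\le C\sigma^{a+2}\le C\sigma^{2a}$. Lemma \ref{l-part} then gives $|S|\le C\sigma^{-2a}\min\{1,(t/\sigma)^a\}$, so that
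\[
\int_0^{y_1}|S|\,dy\le C\int_0^\infty\sigma^{1-a}\min\{1,(t/\sigma)^a\}\,d\sigma\le Ct^{2-a}.
\]
By \eqref{far} and \eqref{W}, $\int_{y_1}^\infty(|S|+\eta_t^2\eta^{-3})\,dy\le CB^2t\le Ct^{2-a}$ for $T$ small. Finally,
\begin{equation}\label{dom}
\bp\,\eta^{-4}+\eta_t^2\eta^{-3}\le C\mu\qquad\text{for }0<y\le y_1 .
\end{equation}
Thus the right-hand side of the equation for $\tilde w$ is bounded in $L^1$. Since $\eta\le C$, \eqref{wb} follows from \eqref{ell1}.

Next, apply \eqref{ell2} with $V=\eta^{-4}$:
\begin{equation}\label{ratio}
1+\tilde\xi=\frac{f+\mathcal N}{\mathcal M},\qquad
\mathcal M=\bp\int_0^\infty\eta^{-4}\phi\,dy,\quad
\mathcal N=\int_0^\infty\big(2\eta_t^2\eta^{-3}+S\big)\phi\,dy .
\end{equation}
By \eqref{ell3}, $\bp\int_{y_1}^\infty\eta^{-4}\phi\,dy\le Ct^{3a-2}$. Together with \eqref{dom} this gives $\mathcal M\le C$. Using \eqref{ell3} again, we get
\[
0\le1-\phi\le Ct^{2-3a}y=Ct^{4-2a}(\sigma/t)^{a+2}.
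\]
Let $J=\{y>0:\sigma\le t^{1-(2-a)/4}\}$, which lies in $(0,y_1]$ for $T$ small. On $J$ we have $1-\phi\le Ct^{2-a}$. By \eqref{mu}, the integral of $\mu$ outside $J$ is $O(t^{\gamma_0})$. Therefore
\[
\mathcal M=\bp\int_J\eta^{-4}dy+O(t^{\gamma_0}),\qquad
\mathcal N=2\int_J\eta_t^2\eta^{-3}dy+O(t^{\gamma_0}).
\]
On $J$, Taylor's formula and \eqref{near} give
\begin{align*}
\bp\,\eta^{-4}&=\bp\,\be^{-4}-4\bp\,\be^{-5}\delta+O(t^{3\gamma/2}\mu),\\
2\eta_t^2\eta^{-3}&=2\be_t^2\be^{-3}+4\be_t\be^{-3}\delta_t-6\be_t^2\be^{-4}\delta+O(t^{3\gamma/2}\mu).
\end{align*}
By \eqref{barb} and \eqref{deltab}, on all of $(0,\infty)$ the leading terms on the right are $O(\mu)$, and the terms containing $\delta$ are $O(t^\gamma\mu)$. So their integrals may be extended to $(0,\infty)$ with an error $O(t^{\gamma_0})$. In view of \eqref{balance},
\begin{align*}
\mathcal M&=M-4\int_0^\infty\bp\,\be^{-5}\delta\,dy+O(t^{3\gamma/2}),\\
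f+\mathcal N&=M+\int_0^\infty\big(4\be_t\be^{-3}\delta_t-6\be_t^2\be^{-4}\delta\big)dy+O(t^{3\gamma/2}),
\end{align*}
and both integrals are $O(t^\gamma)$. Substituting in \eqref{ratio} and recalling \eqref{K}, we obtain \eqref{xib}.
\end{proof}

\begin{prop}\label{p-fix}
There are $B$, $T$ and $w\in\mathcal W$ for which Lemmas \ref{l-part} and \ref{l-press} apply and $\tilde p=p$.
\end{prop}

\begin{proof}
With $R$ as in \eqref{xib}, define
\[
\mathcal Tw=\tilde w+\bp\,(\mathcal SR-\tilde\xi)\,e^{-y}.
\]
Then $\mathcal Tw(t,0)=\bp(1+\mathcal SR)$. By \eqref{S} and \eqref{xib}, $|\mathcal SR|\le CT^{\gamma/2}t^\gamma\le t^\gamma$ for $T$ small. By \eqref{wb}, the $L^1$ norm and the Lipschitz constant of $\mathcal Tw(t,\cdot)$ are at most a constant $C_*$ that does not depend on $B$. We choose $B=\max\{C_*,1\}$, and then $T$ small. Then $\mathcal Tw$ satisfies \eqref{W}.

We next check compactness. Let $t_1>0$. On $[t_1,T]\times(0,\infty)$, the functions $\eta$, $1/\eta$, $\eta_t$ and $\eta_{tt}$ are bounded uniformly in $w\in\mathcal W$. So the coefficients of \eqref{ptilde} are uniformly Lipschitz in $t$, and by Lemma \ref{l-ell} (i) so is $\tilde p$. Hence $\tilde w$ and $\tilde\xi$ are equicontinuous for $t\ge t_1$. Convolution with a fixed integrable function maps bounded sets of $L^\infty$ to equicontinuous sets. By Lemma \ref{l-inv}, the functions $K\xi$, $R$ and $\mathcal SR$ are therefore equicontinuous for $t\ge t_1$ as well. Thus $\mathcal T$ maps $\mathcal W$ into a compact subset of $\mathcal W$, by the Arzel\`a--Ascoli theorem.

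To prove continuity, let $w_n\to w$ in $\mathcal W$. For fixed $y>0$, the solutions $\eta_n$ of \eqref{part} are bounded away from zero, and $w_n(\cdot,y)\to w(\cdot,y)$ in $L^1(0,T)$. So $(\eta_n,\partial_t\eta_n)\to(\eta,\eta_t)$ pointwise. For fixed $t>0$, the functions $\tilde p_n(t,\cdot)$ are bounded in $W^{2,\infty}(0,\infty)$, and each limit point solves \eqref{ptilde}. By uniqueness, $\tilde p_n(t,\cdot)\to\tilde p(t,\cdot)$ locally uniformly. Dominated convergence gives $K\xi_n\to K\xi$ and then $\mathcal SR_n\to\mathcal SR$ pointwise. By equicontinuity, $\mathcal Tw_n\to\mathcal Tw$ locally uniformly.

Lemma \ref{l-schauder} now provides $w=\mathcal Tw$. Evaluating at $y=0$ gives $\xi=\mathcal SR$. By \eqref{S} and \eqref{xib},
\[
\xi-K\xi=R=\tilde\xi-K\xi .
\]
Hence $\tilde\xi=\xi=\mathcal SR$, and $w=\mathcal Tw=\tilde w$.
\end{proof}

\subsection{Regularity and conclusion}

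From now on $B$, $T$ and $w$ are those of Proposition \ref{p-fix}. We extend $\eta$ and $p$ as even functions of $y$. For $0<t\le T$ they satisfy \eqref{ode} for $y\neq0$. They also satisfy \eqref{ell} on $\R$, because $p_y(t,0)=0$. By \eqref{wb} and Lemma \ref{l-p0},
\begin{equation}\label{pb}
\|p(t)-1\|_{H^1}+\|p_y(t)\|_\infty\le C,\qquad 0<t\le T .
\end{equation}

\begin{lem}\label{l-reg}
Let $0<t_1<T$. For $t\in[t_1,T]$, the functions $\eta-1$ and $\eta_t$ extend continuously to $y=0$ and are smooth for $y\neq0$. They are bounded in $C^\kappa$, and in $H^s$ for every $s<\frac12+\kappa$, uniformly in $t$.
\end{lem}

\begin{proof}
For $y$ in a compact subset of $(0,\infty)$, the depth $\eta$ is bounded away from zero on $[0,T]$. There \eqref{ell} makes $p$ two derivatives smoother in $y$ than $(\eta,\eta_t)$, uniformly in $t$, and \eqref{part} makes $(\eta,\eta_t)$ as smooth as $p$. Starting from \eqref{pb}, we obtain smoothness for $y\neq0$. The derivative $\eta_y$ solves
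\begin{equation}\label{etay}
(\eta_y)_{tt}+2p\,\eta^{-3}\eta_y=p_y\eta^{-2},\qquad \eta_y(0,y)=\eta_0'(y),\quad \eta_{yt}(0,y)=0 .
\end{equation}
By \eqref{pb} and Gronwall's inequality, $\eta_y$ and $\eta_{yt}$ are bounded in $L^2\cap L^\infty$ on $[y_1,\infty)$. By \eqref{far}, so are $\eta-1$ and $\eta_t$.

Let $0<y\le y_1$, and put $c_1=2p\eta^{-3}-\bar c$. By \eqref{near} and \eqref{Q},
\[
|c_1|\le C\big(t^{3a-2+\gamma}+\sigma^{a+2}\big)\rho^{-3a}\le C\rho^{\gamma-2},
\]
since $\gamma<4-2a$ and $\rho\le2$. Thus $\int_0^T\rho|c_1|\,dt\le C$, and Lemma \ref{l-lin} applies to \eqref{etay}. As $|\eta_0'|\le C\sigma^{-2}$ and $|p_y\eta^{-2}|\le C\rho^{-2a}$, it gives
\[
\frac{|\eta_y|+\rho|\eta_{yt}|}{\rho^{1/2}}\le C\sigma^{-5/2}+C\int_0^t(t'+\sigma)^{1/2-2a}dt'\le C\big(\sigma^{-5/2}+\sigma^{3/2-2a}\big)\le C\sigma^{-5/2}.
\]
Now $\sigma^{-5/2}=Cy^{\kappa-1}$. Hence, for $t\ge t_1$,
\[
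|\eta_y|+|\eta_{yt}|\le C(t_1)\,|y|^{\kappa-1},\qquad 0<|y|\le y_1 .
\]
The even functions $\eta$ and $\eta_t$ therefore extend continuously to $y=0$. They are bounded in $C^\kappa$, and in $W^{1,r}(-y_1,y_1)$ for $1<r<1/(1-\kappa)$. These exponents are less than $2$, so the embedding $W^{1,r}\subset H^{3/2-1/r}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $\frac12<s<\frac12+\kappa$. By Lemmas \ref{l-part}, \ref{l-reg} and \ref{l-tame}, on each interval $[t_1,T]$ the depth is bounded away from zero, and $\eta_t$ and $p\eta^{-2}-1$ are bounded in $H^s$. So $(\eta-1,\eta_t)$ is Lipschitz in time with values in $H^s\times H^s$. It is therefore a $C^1$ solution of \eqref{ode}--\eqref{ell} in this space for $0<t\le T$. Define
\[
v(t,y)=-\int_0^tp_y(t',y)\,dt',\qquad q(t,y)=\int_0^y\frac{dy'}{\eta(t,y')} .
\]
By \eqref{pb}, $\|v(t)\|_2+\|v(t)\|_\infty\le Ct$. The function $v$ is odd, and it is continuous at $y=0$ by dominated convergence. For $y\ne0$ we have $(1/\eta)_{tt}=-p_{yy}$ and $\eta_t(0,y)=0$, so $v_y=(1/\eta)_t$. Hence $v(t)\in H^{s+1}$, $q_t=v$, and \eqref{lag} holds.

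We now restore the direction of time by setting
\[
h\big(T-t,q(t,y)\big)=\eta(t,y),\qquad u\big(T-t,q(t,y)\big)=-v(t,y),\qquad 0<t\le T .
\]
By Section 2, $(h,u)\in C([0,T);X^s)$ is a solution of \eqref{sgn}, and $u_x(T-t,q)=\eta_t/\eta$. The map $q(T,\cdot)$ is odd, bi-Lipschitz, and smooth for $y\ne0$. Thus i) follows from Lemma \ref{l-reg}.

Letting $y\to0$ in \eqref{near} and using \eqref{Phi}, we find
\[
\eta(t,0)=At^a(1+O(t^\gamma)),\qquad \eta_t(t,0)=aAt^{a-1}(1+O(t^\gamma)).
\]
This gives the two limits in ii). Since $h(t,0)\to0$ as $t\uparrow T$, the solution cannot be continued in $X^s$. By the uniqueness in Theorem \ref{t-lwp}, its lifespan is $T$.

Finally, Lemma \ref{l-part} shows that, as $t\to0$, $\eta\to\eta_0$ and $\eta_t\to0$ in $L^2\cap L^\infty$, while $1/\eta\le C/\eta_0\in L^1_{\rm loc}$. Hence $q(t,y)\to\int_0^y\eta_0^{-1}$, and this convergence is uniform because $|q_t|\le Ct$. Since $H$ is uniformly continuous, $h\to H$ and $u\to0$ uniformly. Passing to the limit in the conserved quantity \eqref{energyL}, we obtain
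\[
E=\int_\R\frac{(\eta_0-1)^2}{\eta_0}\,dy=\int_\R(H-1)^2dx .
\]
This proves iii).
\end{proof}

\end{document}
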